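\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\la}{\lessapprox}
\newcommand{\T}{\mathbb{T}_\lambda^3}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Supercritical NLS on tori]{Global regularity and growth of Sobolev norms for energy supercritical NLS on tori: Logarithmic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing equation $(i\partial_t+\Delta)u=|u|^4u\log^\gamma(e+|u|^2)$ has global smooth solutions on every rectangular $3$-torus, rational or irrational, for arbitrary smooth data and all $\gamma$ below an absolute positive constant. On Diophantine tori the $H^2$ norm grows at most polynomially.
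\end{abstract}

\maketitle

\section{Introduction}
Let $\T=\prod_{j=1}^3\mathbb{R}/(\lambda_j\mathbb{Z})$ be a rectangular torus and let $\gamma\geq0$. We study the defocusing equation
\begin{equation}\label{nls0}
(i\partial_t+\Delta)u=|u|^4u\,\log^\gamma(e+|u|^2),\qquad u(0)=u_0,
\end{equation}
on $\mathbb{R}\times\T$. It conserves the energy
\[E[u]=\frac12\int_{\T}\big(|\nabla u|^2+\Phi(|u|^2)\big)\,dx,\qquad \Phi(\rho)=\int_0^\rho r^2\log^\gamma(e+r)\,dr.\]
For $\gamma=0$ the equation is energy critical and globally well-posed in $H^1$ (see \cite{HTT,IP,Str,KV3,Kw}). In this case Deng \cite{De} proved polynomial bounds for higher Sobolev norms, for small energy and almost every $\lambda$. For $\gamma>0$ the equation is energy supercritical: a fixed amount of energy behaves more and more nonlinearly as it concentrates. We show that, for small $\gamma$, solutions are nevertheless global, with no condition on the size of the data or on the torus.

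\begin{thm}\label{main}
There is an absolute constant $C_*\geq1$ with the following property. Let $0\leq\gamma\leq 1/(2C_*)$, let $\lambda\in(\mathbb{R}^+)^3$ be arbitrary, and let $u_0\in H^2(\T)$. Then \eqref{nls0} has a unique global solution $u\in C(\mathbb{R};H^2)$. It is smooth if $u_0$ is smooth, and
\[\|u(t)\|_{H^2}\leq\exp\big(C_0(1+|t|)^{1/(1-C_*\gamma)}\big),\]
where $C_0$ depends only on $\lambda$ and $\|u_0\|_{H^2}$.
\end{thm}

Call $\lambda$ \emph{Diophantine with exponent $d$} if some ratio $\alpha=\lambda_i^2/\lambda_j^2$ satisfies $|q\alpha-p|\gtrsim q^{-d}$ for all integers $p$ and $q\geq1$. Almost every $\lambda$ is Diophantine with exponent $2$.

\begin{thm}\label{main2}
If, in Theorem \ref{main}, $\lambda$ is Diophantine with exponent $d$, then
\[\|u(t)\|_{H^2}\leq C_0(1+|t|)^{C(d)},\]
where $C(d)$ depends only on $d$.
\end{thm}

\begin{rem}
As far as we know, Theorem \ref{main} is the first global regularity result for all smooth data for an energy supercritical NLS on a compact domain. It includes the square torus, on which free waves refocus perfectly.
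\end{rem}
\begin{rem}
For $\gamma=0$ the proof makes the large data theory on tori quantitative. With $Q=C(\lambda)(1+E[u])^{C_*}$, Propositions \ref{count} and \ref{growth} give, on every torus,
\[\int_0^1\|u\|_{L^\infty}^4\,dt\leq e^{Q},\qquad \|u(t)\|_{H^2}\leq e^{Q(1+|t|)}(1+\|u_0\|_{H^2}).\]
\end{rem}
\begin{rem}
We have not computed $C_*$, which is very large, and we do not claim that the growth rates are sharp. We only treat $H^2$, which controls $H^s$ for $1<s\leq 2$. Nothing is proved about supercritical powers, for which blowup is known to occur in higher dimensions \cite{MRRS,CGSS}.
\end{rem}

\subsection{Background and main ideas}
Polynomial bounds for subcritical equations go back to Bourgain \cite{B2}; see also \cite{PTV,DG}. Deng's critical result rests on the long-time Strichartz estimates of \cite{DGG}, and Zhu \cite{Z} extended it to generic $4$-tori, again for small energy. The large data theory of Ionescu and Pausader \cite{IP} uses concentration compactness and the Euclidean theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT2}, and gives no explicit dependence on the energy. Slightly supercritical equations were introduced by Tao \cite{T2} for radial waves. For NLS, Roy \cite{R} treated radial data on $\mathbb{R}^3$ and $\mathbb{R}^4$ with a small power of $\log\log$.

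While $\|u\|_{H^2}\leq H$, equation \eqref{nls0} is a critical equation whose energy and coupling constant are at most $B\sim\log^\gamma H$. It is therefore enough to prove that $\log\|u\|_{H^2}$ increases by at most $B^C$ in unit time. We do this in three steps. Call $(t,N)$ a \emph{bubble} if $\|P_Nu(t)\|_{L^\infty}\geq\eta N^{1/2}$, where $\eta$ is a negative power of $B$.

First, every bubble is either fed by an incoming free wave or preceded by a nearby bubble of lower frequency. To prove this we apply the interaction Morawetz identity \cite{CKSTT1} to the difference between $u$ and a free wave launched at an earlier time. Each bubble in the resulting chain leaves energy behind, so the chain has length at most $B^C$. Chains of this kind appear in \cite{B3,T1,T3}. The low frequency decay that we use is modeled on \cite{KV1}, and the use of mass conservation against cascades comes from \cite{CKSTT2}.

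Second, we estimate how much of the radiation emitted in the past can refocus. Low frequencies act as a potential, which we remove by a gauge and a resonance count, following \cite{De}. The remaining terms are handled by kernel bounds, in the spirit of the extinction lemma of \cite{IP}. This bounds the spacetime norm on unit intervals by $\exp(B^C)$, and it is enough for Theorem \ref{main2}. On a rational torus, however, it only controls the frequency for a time $\exp(-B^C)$, which is too short for any positive power of $\log$.

The third step removes this loss. Just above a long range of frequencies without bubbles, the amount of nonlinear activity is bounded by a \emph{power} of $B$, although the total activity may be exponential. This is a long-time Strichartz estimate in the sense of \cite{Do,KV2}, proved by downward induction on the frequency. It prevents bubbles from entering such a range from above. To prevent them from entering from below, we place the range where the minimum in time of the low frequency energy is nearly independent of the cutoff. The range then blocks the flow of energy for a time $B^{-C}$.

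The proof uses neither the theorem of \cite{CKSTT2} nor the critical local theory on tori.

\subsection{Notation}
We write $\|\cdot\|_p$ for norms in $x$. The letters $C$ and $c$ denote large and small positive absolute constants, which may change from line to line. Constants in $\lesssim$ may depend on $\lambda$. There is a parameter $B$, large depending on $\lambda$, and
\[X\la Y\quad\text{means}\quad X\leq B^CY.\]

The letters $K,M,N$ denote powers of two that are at least $1$. Real numbers used as frequencies are rounded to powers of two. Put $\theta(K,N)=\min(K/N,N/K)$. Fix a smooth even $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $P_{\leq N}$ have symbol $\prod_j\chi(n_j/N)$ at the frequency $\xi=(2\pi n_j/\lambda_j)_j$. Set $P_1=P_{\leq1}$ and $P_N=P_{\leq N}-P_{\leq N/2}$ for $N\geq2$, and write $u_N$, $u_{\leq N}$, $u_{>N}$ as usual.

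\subsection{Plan of the paper}
Section \ref{prep} defines the norms and proves the basic linear and nonlinear estimates. The three steps above occupy Sections \ref{bub}, \ref{long} and \ref{incr}. Both theorems are deduced in Section \ref{fin}.

\section{Preparations}\label{prep}
Until Section \ref{fin}, $u$ is a smooth solution, on a compact time interval, of
\begin{equation}\label{nls}(i\partial_t+\Delta)u=F(u)=f(|u|^2)u.\end{equation}
We assume that $f$ is smooth and nondecreasing, and that
\begin{equation}\label{hyp}|f^{(j)}(\rho)|\leq B\rho^{2-j}\quad(j=0,1,2),\qquad\|u(t)\|_{H^1}\leq B.\end{equation}
The energy is defined with $\Phi(\rho)=\int_0^\rho f$. We write $DF(a)g=F_z(a)g+F_{\bar z}(a)\bar g$. Note that $F_z$ is real and that $|D^jF(a)|\la|a|^{5-j}$ for $j\leq2$. The assumptions are preserved by the time reversal $u(t)\mapsto\bar u(-t)$.

Fix absolute constants $1\ll C_1\ll C_2$. Let $\eta=B^{-C_1}$, let $\Lambda\sim B^{C_2}$ be a power of two, and put
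\[A_0=2^{\Lambda^{16}},\qquad A=2^{\Lambda^{17}},\qquad L=2^{\Lambda^{18}},\qquad L_1=2^{\Lambda^{36}}.\]
The constants $C$ and $c$ never depend on $C_1$ or $C_2$.

\subsection{Definition of norms}
\begin{df}
Let $e_K(t)=K\|u_K(t)\|_2$ and $b_K(t)=K^{-1/2}\|u_K(t)\|_\infty$. The pair $(t,K)$ is a \emph{bubble} if $b_K(t)\geq\eta$. A \emph{$K$-cell} is an interval $[jK^{-2},(j+1)K^{-2})$ with $j\in\mathbb{Z}$. For an interval $I$ define
\[Z_K=\sum_{K\text{-cells }J}\ \sup_{J\cap I}b_K^3,\qquad z_K=K^2\int_Ib_K^{7/2}\,dt,\qquad\sigma_N=N^2\int_I\sup_{K>N}b_K^{7/2}\,dt,\]
and $\sigma_\infty=0$. Let $Z=\sum_KZ_K$ and $\wt Z_K=\sum_{K'\leq K}(K'/K)^{1/42}Z_{K'}$, and define $z$ and $\wt z_K$ in the same way. We display the argument $I$ when needed.
\end{df}
The quantities $z_K$ and $\sigma_N$ are additive in $I$, and $Z_K$ is subadditive. All the sums are finite because $u$ is smooth. We have $b_K\lesssim e_K$, $\sum e_K^2\la1$ and $z_K\leq Z_K\sup_Ib_K^{1/2}$. Moreover
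\begin{gather}
\|u_K\|_p\la K^{1/2-3/p}b_K^{1-2/p}\qquad(2\leq p\leq\infty),\label{lp}\\
\sigma_K\leq(K/N)^2\sigma_N+\sum_{K<K'\leq N}(K/K')^2z_{K'}\qquad(K\leq N),\label{sig1}\\
\max(z_K,\sigma_K)\leq(K/N)^2\sigma_N\qquad(K>N).\label{sig2}
\end{gather}

\begin{df}
Let $b_K(t;s)=K^{-1/2}\|e^{i(t-s)\Delta}u_K(s)\|_\infty$. If $I$ has left endpoint $t_0$, the \emph{incoming amplitude} at $t\in I$ is
\[\ell_K(t)=\sup\{b_K(t;s):\ s=t_0\ \text{ or }\ t_0\leq s\leq t-c_0/K\},\]
where $c_0=c_0(\lambda)$ is the constant in \eqref{k1} below.
\end{df}

\subsection{Linear estimates}
Put
\[\kappa_N(t)=N^{-3}\sup_{|t'-t|\leq2N^{-2}}\|e^{it'\Delta}P_{\leq2N}\|_{L^1\to L^\infty}\lesssim1.\]
\begin{prop}[Kernel bounds]\label{kernel}
There is $c_0=c_0(\lambda)>0$ such that, for all intervals $J$ and all $r>4/3$,
\begin{gather}
\|e^{it\Delta}P_{\leq2N}\|_{L^1\to L^\infty}\lesssim\min(N^3,|t|^{-3/2})\qquad(|t|\leq c_0/N),\label{k1}\\
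N^2\int_J\kappa_N\lesssim1+N^{1/2}|J|,\qquad N^2\int_J\kappa_N^r\lesssim_r1+|J|,\label{k2}\\
\kappa_N(t)\lesssim|t|^{3/2}+N^{-3/2}\qquad(|t|\geq c_0/N).\label{k3}
\end{gather}
If $\lambda$ is Diophantine with exponent $d$, there is $\nu=\nu(d)\in(0,1)$ such that
\begin{equation}\label{k4}\kappa_N(t)\lesssim N^{-\nu}\qquad(c_0/N\leq|t|\leq N^\nu).\end{equation}
\end{prop}
\begin{proof}
The kernel is a constant times a product of three sums $\sum_n\chi(n/2N)e^{2\pi i(ny-n^2\alpha)}$, with $\alpha=\alpha_j=2\pi t/\lambda_j^2$. We use the Weyl bound (\cite[Lemma 3.18]{B1}, see also \cite{KV3}). It states that if $(a,q)=1$, $1\leq q\leq2N$ and $|\alpha-a/q|\leq1/(2Nq)$, then such a sum is
\[\lesssim Nq^{-1/2}\big(1+N|\alpha-a/q|^{1/2}\big)^{-1}.\]
Such a fraction always exists, by Dirichlet's theorem. Taking $a/q=0/1$ gives \eqref{k1}. If $|\alpha|\gtrsim1/N$, then either $a=0$ and the sum is $\lesssim N^{1/2}$, or $1/q\lesssim|\alpha|$. This gives \eqref{k3}.

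For dyadic $Q\leq2N$ let $G_Q(\alpha)=Q^{-3/2}\sum(1+N^2|\alpha-a/q|)^{-3/2}$, summed over the reduced fractions with $Q\leq q<2Q$. Then $\kappa_N(t)\lesssim\sum_j\sum_QG_Q(\alpha_j)$. The fractions are separated by $\gtrsim Q^{-2}$, so
\[G_Q\lesssim Q^{-3/2},\qquad N^2\int_JG_Q\lesssim Q^{-3/2}(1+Q^2|J|).\]
Summing the resulting $L^1$ and $L^r$ norms over $Q$ gives \eqref{k2}.

Finally let $N$ be large, and suppose that $\kappa_N(t)\geq N^{-\nu}$ in the range of \eqref{k4}. At a nearby time we then have $q_j\lesssim N^{2\nu}$, $|\alpha_j-a_j/q_j|\lesssim N^{2\nu-2}$ and $1\leq|a_j|\lesssim N^{3\nu}$ for every $j$. Hence $|a_iq_j\lambda_i^2/\lambda_j^2-a_jq_i|\lesssim N^{6\nu-2}$, where $1\leq|a_iq_j|\lesssim N^{5\nu}$. This is impossible if $\nu$ is small in terms of $d$.
\end{proof}

\begin{prop}[Strichartz estimates]\label{stri}
Let $|I|\leq1$, with left endpoint $t_0$, and set
\[\|w\|_{p,K}=K^{-1/2}\Big(\sum_{K\text{-cells }J}\ \sup_{J\cap I}\|w(t)\|_\infty^p\Big)^{1/p}.\]
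Suppose that $(i\partial_t+\Delta)w=G+R$, and that the Fourier supports of $w$, $G$, $R$ lie in that of $P_{\leq K}$. Then
\[\|w\|_{3,K}\lesssim K\|w(t_0)\|_2+K\int_I\|G\|_2\,dt+\Big(K^2\int_I\big(K^{1/2}\|R\|_1\big)^{3/2}dt\Big)^{2/3}.\]
If $R=0$, the same holds with $\|w\|_{p,K}$ on the left, for every $p>8/3$.
\end{prop}
\begin{proof}
For $t$ and $s$ in cells whose indices differ by $j$, we have $\|e^{i(t-s)\Delta}P_{\leq2K}\|_{L^1\to L^\infty}\leq K^3k_j$, where $k_j$ is the infimum of $\kappa_K$ on the $j$-th cell. By \eqref{k2}, the sequence $(k_j)_{|j|\leq 2K^2}$ is bounded in $\ell^{p/2}$. The discrete Young inequality now gives the bound for $R$, and, through $TT^*$, the homogeneous estimate. The bound for $G$ follows by Minkowski's inequality.
\end{proof}
Since $\sum e_K^3\la1$, we deduce that for $|I|\leq1$,
\begin{equation}\label{lincount}
\#\Big\{(K,J):\ J\text{ is a $K$-cell and }\sup_{t\in J\cap I}b_K(t;t_0)\geq\tfrac1{2\Lambda}\Big\}\la\Lambda^3.
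\end{equation}

\subsection{Nonlinear estimates}
Put $U_K=\sum_{K'\leq K}\|u_{K'}\|_\infty$ and $q_K=\|u_K\|_\infty U_K^3$.
\begin{prop}\label{nonl}
The following estimates hold.
\begin{enumerate}
\item For $K\geq2$,
\begin{equation}\label{l1}K^{1/2}\|u_{>K}\|_5^5\la\sup_{K'>K}b_{K'}^3,\qquad K^{1/2}\|P_KF(u)\|_1\la\sup_{K'}\theta(K,K')^{1/3}b_{K'}^3.\end{equation}
\item On any interval,
\begin{equation}\label{qk}\|U_K\|_{L_t^{21/5}}^3\la K^{1/14}\wt z_K^{\,5/7},\qquad\int q_K\,dt\la\wt z_K,\qquad\int\|u\|_\infty^4\,dt\la z.\end{equation}
\item Let $|I|\leq1$, and let $n$ be the number of pairs $(K,J)$ such that $J$ is a $K$-cell and $(t,K)$ is a bubble for some $t\in J\cap I$. Then
\begin{equation}\label{zn}Z\la1+z,\qquad Z\la1+n.\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
(1) The first bound follows from \eqref{lp}. For the second, let $\beta=\sup\theta(K,K')^{1/9}b_{K'}$. By \eqref{lp}, $\|u_{>K}\|_5^5\la K^{-1/2}\beta^3$ and $\|u_{\leq K}\|_8^4\la K^{1/2}\beta^3$. It remains to note that
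\[\|P_KF(u)\|_1\lesssim\|F(u)-F(u_{\leq K})\|_1+K^{-1}\|\nabla F(u_{\leq K})\|_1\la\|u_{>K}\|_5^5+K^{-1}\|u_{\leq K}\|_8^4.\]

(2) We have $\|u_K\|_{L_t^{21/5}L_x^\infty}\la K^{1/42}z_K^{5/21}$ and $\|u_K\|_{L_t^{7/2}L_x^\infty}=K^{-1/14}z_K^{2/7}$. H\"older's inequality gives the first two bounds. The third follows from $\|u\|_\infty^4\lesssim\sum_Kq_K$.

(3) Divide $I$ into at most $1+z$ intervals on which $z\leq1$. On each of them $\|F(u)\|_{L^1_tH^1_x}\la1$ by \eqref{qk}, so $Z\la1$ by Proposition \ref{stri}. This proves the first bound. Since $z\leq\eta^{1/2}Z+B^Cn$, the second follows.
\end{proof}

By \eqref{k1} and Duhamel's formula, started at $\max(t_0,t-c_0/K)$ if this is less than $t_1$, we have for $t_0\leq t_1\leq t$
\begin{equation}\label{star}
b_K(t;t_1)\leq\ell_K(t)+B\int_{t_0}^{t_1}\frac{K^2}{(1+K^2|t-s|)^{3/2}}\,K^{1/2}\|P_KF(u(s))\|_1\,ds.
\end{equation}

\begin{lem}\label{env}
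Let $\omega_K(t)>0$ be a weight on $I$ with $\sup b/\omega<\infty$ and
\[\omega_{K'}(t)\leq\theta(K,K')^{-1/3}\omega_K(t),\qquad\omega_K(s)\leq(1+K^2|t-s|)^{1/3}\omega_K(t).\]
Suppose that whenever $\omega_K(t)<1$, the frequency $K$ is not the lowest one, $(t,K)$ is not a bubble, and $\ell_K(t)\leq\omega_K(t)$. Then $b_K(t)\la\omega_K(t)$ for all $K$ and all $t\in I$.
\end{lem}
\begin{proof}
Let $Q=\sup b/\omega$. Where $\omega\geq1$ we have $b\la\omega$. Therefore $b^3\la(1+\eta^2Q)\omega$ everywhere. Where $\omega<1$, \eqref{star} with $t_1=t$ and \eqref{l1} give $b\la(1+\eta^2Q)\omega$. Hence $Q\la1+\eta^2Q$, and so $Q\la1$.
\end{proof}

\subsection{Propagation of the $H^2$ norm}
We use a modified energy of the type found in \cite{PTV}.
\begin{prop}\label{h2}
For every $M$ and every $t\in I=[t_0,t_1]$,
\[\|u(t)\|_{H^2}\la\big(1+\|u(t_0)\|_{H^2}+MZ\big)\exp\Big(B^C\sum_{K>M}\wt z_K\Big).\]
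\end{prop}
\begin{proof}
Let $\rho=|u|^2$ and $\Psi(\rho)=\int_0^\rho2rf(r)f'(r)\,dr$. Define
\[\mathcal E=\|u_t\|_2^2-\int\Big(\tfrac12f'|\nabla\rho|^2+\Psi\Big)=\|\Delta u\|_2^2+\int\Big(2f|\nabla u|^2+\tfrac12f'|\nabla\rho|^2+\int_0^\rho f^2\Big).\]
Then $\mathcal H=(B^2+\mathcal E)^{1/2}$ satisfies $\|u\|_{H^2}+\|u_t\|_2\la\mathcal H\la1+\|u\|_{H^2}$. Here we used $\|F(u)\|_2\la\|u\|_\infty^2\la\|u\|_{H^2}$. Differentiating \eqref{nls} in time gives
\[\frac d{dt}\|u_t\|_2^2=2\int f'\rho_t\im(u\bar u_t)=\int f'\rho_t\big(-\Delta\rho+2|\nabla u|^2+2f\rho\big).\]
Integrating the first term by parts, we get $\mathcal E'=\int\rho_t(\frac12f''|\nabla\rho|^2+2f'|\nabla u|^2)$. Thus $|\mathcal H'|\la\|u\|_\infty^3\|\nabla u\|_4^2$. Apply the inequality $\|\nabla g\|_4^2\lesssim\|g\|_\infty\|\Delta g\|_2$ to $u_{\leq M}$ and to $u_{>M}$. This gives
\[|\mathcal H'|\la M\|u\|_\infty^4+\mathcal H\sum_{K>M}q_K.\]
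We conclude by \eqref{qk} and Gronwall's inequality.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}
\subsection{Chains of bubbles: mass and Morawetz estimates}\label{bub}
Fix an interval $I$ with left endpoint $t_0$.
\begin{prop}\label{anc}
Let $(t,N)$ be a bubble with $t\in I$ and $N\geq\Lambda^7$. Then there are $s\in I$ with $0\leq t-s\leq\Lambda^2N^{-2}$, and a frequency $K$, such that one of the following holds:
\begin{enumerate}
\item[(a)] $(s,K)$ is a bubble and $N/\Lambda\leq K\leq N/2$;
\item[(b)] $\ell_K(s)\geq1/\Lambda$ and $N/\Lambda\leq K\leq\Lambda N$.
\end{enumerate}
\end{prop}

In the proofs of this subsection we replace $u$ by $N^{-1/2}u(t+\cdot/N^2,\cdot/N)$, so that the bubble is $(0,1)$. The torus then has sides $N\lambda_j$, and dyadic frequencies start at $1/N$. This scaling preserves the bounds on $f$, the norms $\|\nabla u\|_2$ and $\|u\|_6$, the quantities $b$, $e$, $\ell$, the estimates \eqref{lp}, \eqref{l1}, \eqref{star}, and Lemma \ref{env}. The dispersive bound \eqref{k1} holds for frequencies up to $\Lambda$ and times up to $\Lambda^2$.

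Given $\delta>0$, put $f^\flat=\min(f,f(\delta^2))$ and $f^\sharp=f-f^\flat$, and split $F=F^\sharp+F^\flat$ accordingly. The function $f^\sharp$ is nondecreasing, and
\[\|F^\flat(u)\|_2\la\delta^2,\qquad Y(t):=\|F^\sharp(u(t))\|_1\la\int_{|u|>\delta}|u|^5.\]

\begin{lem}\label{mor}
In the rescaled variables, let $v(t)=P_{\leq R}e^{i(t-t_1)\Delta}u(t_1)$ and $w=u-v$ on $[t_1,t_1+T]$. Then
\begin{equation}\label{mass}\sup\|w\|_2^2\la R^{-2}+\int\|v\|_\infty Y\,dt+T^2\delta^4.\end{equation}
If $\sup\|w\|_2^2\la m$ with $m\geq1$, then
\begin{equation}\label{morw}\int\|w\|_4^4\,dt\la m^{3/2}+(mR+m^{1/2})\int\|v\|_\infty Y\,dt+Tm(\delta^2+m/N).\end{equation}
\end{lem}
\begin{proof}
We have $(i\partial_t+\Delta)w=F(u)$ and $\|\nabla w\|_2+\|w\|_6\la1$. Let $\rho=|w|^2$ and $p=\im(\bar w\nabla w)$. Since $\bar uF^\sharp(u)$ is real,
\[\rho_t=-2\dv p+2r,\qquad r=\im(\bar wF(u))=-\im(\bar vF^\sharp(u))+\im(\bar wF^\flat(u)).\]
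Thus $\|r\|_1\la\|v\|_\infty Y+\delta^2\|w\|_2$. As $\|w(t_1)\|_2\la R^{-1}$, this proves \eqref{mass}.

Choose an even periodic function $\phi$ which equals $|x|$ on a ball of radius $\sim N$ around $0$, and which elsewhere is smooth with $|\nabla^k\phi|\lesssim N^{1-k}$. Let $X=\nabla\phi*\rho$ and $\mathcal M=\int X\cdot p$. Then
\[\|X\|_\infty\la m,\qquad\|\dv X\|_\infty\lesssim\|w\|_2\|w\|_6\la m^{1/2},\qquad|\mathcal M|\la m^{3/2}.\]
The local conservation laws for mass and momentum give the interaction Morawetz identity
\begin{align*}
\mathcal M'={}&2\iint\partial_{jk}\phi(x-y)\big[\re(\partial_j\bar w\,\partial_kw)(x)\rho(y)-p_j(x)p_k(y)\big]-\frac12\iint\Delta^2\phi(x-y)\rho(x)\rho(y)\\
&+2\iint\nabla\phi(x-y)\cdot p(x)\,r(y)+\int\Big[2X\cdot\re\big(\overline{F(u)}\nabla w\big)+\dv X\,\re\big(\overline{F(u)}w\big)\Big].
\end{align*}
On the ball, $\nabla^2\phi\geq0$ and $\Delta^2\phi=-8\pi\delta_0$. By symmetry and Cauchy--Schwarz, the first line is therefore at least $4\pi\|w\|_4^4-B^Cm^2/N$. The term containing $r$ is $\la m^{1/2}\|v\|_\infty Y+m\delta^2$ in absolute value.

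In the last integral, $F^\flat$ contributes $\la m\delta^2$. For $F^\sharp$ write $w=u-v$. The part with $v$ is $\la(mR+m^{1/2})\|v\|_\infty Y$. The part with $u$ equals
\[\int\dv X\,\Big(|u|^2f^\sharp(|u|^2)-\int_0^{|u|^2}f^\sharp\Big)\geq-B^Cm/N,\]
because the bracket lies between $0$ and $B|u|^6$, and $\Delta\phi\gtrsim-1/N$. Integrating in time gives \eqref{morw}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{anc}]
We rescale, restrict to $[t_0,0]$, and suppose that both (a) and (b) fail.

(1) \emph{Decay at low frequencies.} The weight
\[\omega_K(t)=\big(K+(\Lambda K)^{-1}+K|t|/\Lambda\big)^{1/3}\geq\Lambda^{-1/6}\]
satisfies the hypotheses of Lemma \ref{env}, because $\omega_K(t)<1$ forces $1/\Lambda<K\leq1/2$ and $|t|<\Lambda^2$. Hence $b_K(t)\la K^{1/3}$ for $|t|\leq\Lambda$ and $K\geq\Lambda^{-1/2}$. By \eqref{lp}, $\|u_K\|_{9/2}\la\min(K^{1/54},K^{-1/6})$ in this range. Choose $\delta\la\Lambda^{-1/4}$ larger than $2\sup_t\|u_{\leq\Lambda^{-1/2}}\|_\infty$. Interpolating with $L^6$ for the second bound, we obtain
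\begin{equation}\label{92}\int_{|u|>\delta}|u|^{9/2}\la1,\qquad Y(t)\la1\qquad(|t|\leq\Lambda).\end{equation}

Suppose first that $t_0\geq-\Lambda^{1/4}$. Use Lemma \ref{mor} with $t_1=t_0$ and $R=\Lambda$. Frequencies below $1/\Lambda$ contribute $\la\Lambda^{-1/2}$ to $\|v\|_\infty$. So do the others, since (b) fails. By \eqref{mass}, $b_1(0)\lesssim\|w(0)\|_2+\|v(0)\|_\infty\la\Lambda^{-1/8}$, which contradicts $b_1(0)\geq\eta$. From now on $t_0<-\Lambda^{1/4}$.

(2) \emph{Choice of the free wave.} Let $\mathbf P(\alpha,S)$ be the statement that $\int_JY\la|J|^{1-\alpha}$ for every interval $J\subset[-S,0]$ with $|J|\geq1$. By \eqref{92}, $\mathbf P(0,\Lambda^{1/4})$ holds. Assume $\mathbf P(\alpha,S)$, where $\alpha\in\{0,\frac18,\frac5{16}\}$ and $\Lambda^{1/64}\leq S\leq\Lambda^{1/4}$. Let $1\leq T\leq S^{1/4}$ and $-S^{1/4}\leq t_2\leq0$, and set
\[m=T^{1/2-2\alpha},\qquad R=m^{-1/2}.\]
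For $t_1\in[t_2-2T,t_2-T]$, define $v$ and $w$ on $[t_1,t_2]$ as in Lemma \ref{mor}.

Expand $v(t)$ by Duhamel's formula from the time $-S$. In the free term, frequencies $K\leq S^{-1/2}$ contribute $\la S^{-1/4}$ to the $L^\infty$ norm. For the other $K\leq R$, \eqref{star}, \eqref{l1} and the failure of (b) give $b_K(t;-S)\la\Lambda^{-1}+(K^2S)^{-1/2}$, so they also contribute $\la S^{-1/4}$. The term $F^\flat$ contributes $\la SR^{3/2}\delta^2\la S^{-1/4}$. Applying the dispersive bound to $F^\sharp$, we find
\begin{equation}\label{vb}\|v(t)\|_\infty\la T^{-1}+\int_{-S}^{t_1}(t-s)^{-3/2}Y(s)\,ds.\end{equation}
For fixed $t$, the average over $t_1$ of $\mathbf 1_{t_1\leq t}$ times the last integral is at most
\[\int_{-S}^t\min\Big(1,\frac{t-s}T\Big)(t-s)^{-3/2}Y(s)\,ds\la T^{-1/2-\alpha}.\]
Here we decomposed $t-s$ dyadically and used $\mathbf P(\alpha,S)$ and \eqref{92}. We may therefore choose $t_1$ so that
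\begin{equation}\label{choice}\int_{t_1}^{t_2}\|v\|_\infty(Y+T^{-\alpha})\,dt\la T^{-1/2-\alpha}\,T^{1-\alpha}=m.\end{equation}
Then \eqref{mass} gives $\sup\|w\|_2^2\la m$.

(3) \emph{Iteration.} If $\alpha\leq1/8$, then $m\geq1$, and \eqref{morw} gives $\int\|w\|_4^4\,dt\la m^{3/2}$. At each point either $|u|\leq2|w|$ or $|u|\leq2|v|$. So, by \eqref{92},
\[Y\la\|w\|_5^5+\|v\|_\infty^{1/2}\la\|w\|_4^2+\|v\|_\infty^{1/2}.\]
By Cauchy--Schwarz and \eqref{choice},
\[\int_{t_2-T}^{t_2}Y\la T^{1/2}m^{3/4}+T^{1/2}(T^\alpha m)^{1/2}\lesssim T^{7/8-3\alpha/2}.\]
This is $\mathbf P(\frac18+\frac32\alpha,S^{1/4})$. Two applications yield $\mathbf P(\frac5{16},\Lambda^{1/64})$.

Now use (2) with $\alpha=5/16$, $T=\Lambda^{1/256}$ and $t_2=0$. We get $\|w(0)\|_2^2\la T^{-1/8}$, while \eqref{vb} gives $\|v(0)\|_\infty\la T^{-1/2}$. Hence $b_1(0)\la\Lambda^{-1/4096}$. This contradicts $b_1(0)\geq\eta$, since $C_2\gg C_1$.
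\end{proof}

\begin{lem}\label{pers}
If $(t,N)$ is a bubble with $N\geq\Lambda^7$, and $0\leq t'-t\leq\Lambda^2N^{-2}$, then $e_K(t')>\Lambda^{-7}$ for some $K\in[\Lambda^{-6}N,\Lambda N]$.
\end{lem}
\begin{proof}
Rescale, and suppose not. Let $v(s)=P_{\leq\Lambda^{-6}}e^{i(s-t')\Delta}u(t')$ and $w=u-v$. Then $\|v\|_\infty\la\Lambda^{-3}$ and $\|w(t')\|_2\la\Lambda^{-1}$. Since $\im(\bar wF(u))=f(|u|^2)\im(\bar wv)$,
\[\Big|\frac d{ds}\|w\|_2^2\Big|\la\|u\|_6^4\|v\|_\infty\|w\|_3\la\Lambda^{-3}\|w\|_2^{1/2}.\]
Thus $\|w(0)\|_2\la\Lambda^{-2/3}$. As $P_1v=0$, this contradicts $b_1(0)\geq\eta$.
\end{proof}

\begin{cor}\label{chain}
If $(t,N)$ is a bubble with $t\in I$ and $N\geq\Lambda^7A_0$, then $\ell_K(s)\geq1/\Lambda$ for some $s\in I$ and some $K$ with $N/A_0\leq K\leq\Lambda N$ and $0\leq t-s\leq2\Lambda^4K^{-2}$.
\end{cor}
\begin{proof}
Apply Proposition \ref{anc} repeatedly, for as long as (a) holds and for at most $\Lambda^{15}$ steps. We obtain bubbles $(s_j,N_j)$, starting from $(t,N)$, with $N_j/\Lambda\leq N_{j+1}\leq N_j/2$. In particular $N_j\geq\Lambda N/A_0$, and
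\[t-s_j\leq\Lambda^2\sum_{i<j}N_i^{-2}\leq\Lambda^2N_j^{-2}.\]
By Lemma \ref{pers}, each $j$ gives a frequency $K\in[\Lambda^{-6}N_j,\Lambda N_j]$ with $e_K(t)>\Lambda^{-7}$. There are $\la\Lambda^{14}$ such frequencies, and each serves $O(\log\Lambda)$ values of $j$. So the chain stops after fewer than $\Lambda^{15}$ steps, and (b) holds at its last element.
\end{proof}

\subsection{Long time bounds: control of refocusing}\label{long}
We return to the original variables. For $K\geq2$ let $\mathcal D_K=P_K\Delta^{-1}\dv$, so that $\mathcal D_K\nabla=P_K$.

Let $M\leq N\leq\infty$, and put $a=u_{\leq M}$, $y=u_{\leq N}$ and $h=u-y$. Then
\[\nabla F(u)=DF(a)\nabla u+(DF(y)-DF(a))\nabla y+(\nabla DF(a))h+\nabla\big[F(u)-F(y)-DF(a)h\big].\]
Set $W=\sum_{M<K'\leq N}|u_{K'}|U_{K'}^3$. Expanding in dyadic pieces and selecting the largest frequency, we have
\[|DF(y)-DF(a)|\la|y-a|(|a|+|y-a|)^3\lesssim W.\]
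In the same way, the square bracket is $\la|h|W+|h|^2|a|^3+|h|^5$. Using $\|h\|_2\la1/N$, we conclude that for $2\leq K\leq N$,
\begin{equation}\label{dec}P_KF(u)=\mathcal D_K\big(DF(u_{\leq M})\nabla u\big)+\mathcal D_KG_1+P_KG_2+R_K,\end{equation}
where $R_K$ has the Fourier support of $P_K$, and
\begin{equation}\label{dec2}
|G_1|\la W|\nabla y|,\qquad|G_2|\la W|h|,\qquad\|R_K\|_1\la\|h\|_5^5+K^{-2}\|a\|_\infty^3.
\end{equation}
Since $\|a\|_\infty\la M^{1/2}$, \eqref{l1} and \eqref{qk} give
\begin{equation}\label{rk}K^2\int\big(K^{1/2}\|R_K\|_1\big)^{3/2}dt\la(K/N)^2\sigma_N+(M/K)^{1/4}Z.\end{equation}

In the next two lemmas $I=[t_0,t_1]$ and $t\geq t_1$.

\begin{lem}\label{typeI}
Let $M\leq N\leq K$ with $K\geq2$, and let $\mu=\sup_{s\in I}\kappa_K(t-s)$. Suppose that $|G|\leq Wg$ with $\sup_s\|g(s)\|_2\la1$. If $\mathcal T$ is either $\mathcal D_K$ or $K^{-1}P_K$, then
\[K^{-1/2}\int_I\|e^{i(t-s)\Delta}\mathcal TG(s)\|_\infty\,ds\la M^{-c}Z+\mu^c(N/K)^c\wt Z_N.\]
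\end{lem}
\begin{proof}
The kernel of $K^{-1/2}e^{i(t-s)\Delta}\mathcal T$ has $L^2$ norm $\lesssim1$ and $L^\infty$ norm $\lesssim K^{3/2}\kappa_K(t-s)$. The integrand, with the factor $K^{-1/2}$, is therefore
\[\la\sum_{M<K'\leq N}\psi_{K'}U_{K'}^3,\qquad\psi_{K'}=K'^{1/2}\min\big(b_{K'}(s),(K/K')^{3/2}\kappa_K(t-s)\big).\]
For a $K'$-cell $J$, \eqref{k2} shows that $K'^2\int_{J\cap I}(K/K')^{3/2}\kappa_K(t-s)\,ds$ is
\[\lesssim\min\big((K'/K)^{1/2}+K'^{-3/2},\,(K/K')^{3/2}\mu\big)\leq K'^{-3/2}+\mu^{1/8}(K'/K)^{1/4}=:\varepsilon_{K'}.\]
Use $\min(b,x)^{7/2}\leq b^3x^{1/2}$ and Cauchy--Schwarz on each cell. This gives $\int\psi_{K'}^{7/2}\lesssim K'^{-1/4}\varepsilon_{K'}^{1/2}Z_{K'}$. By H\"older and \eqref{qk}, $\int\psi_{K'}U_{K'}^3\la\varepsilon_{K'}^{1/7}\wt Z_{K'}$. Summing over $K'$ proves the lemma, since $1/28>1/42$.
\end{proof}

\begin{lem}\label{low}
Let $M\leq K$ with $K\geq2$. There is a real function $\Theta(s)$, independent of $I$ and $t$, with $|\Theta'|\la1$, such that $\mathcal L=\mathcal D_K(DF(u_{\leq M})\nabla u)-\Theta'u_K$ satisfies
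\[K^{-1/2}\Big\|\int_Ie^{i\Theta(s)}e^{i(t-s)\Delta}\mathcal L(s)\,ds\Big\|_\infty\la(M/K)^c(1+|I|+Z).\]
\end{lem}
\begin{proof}
For bounded $K$ this follows from \eqref{qk} with $\Theta=0$, so let $K$ be large. Put $M_0=K^{1/100}$. If $M>M_0$, Lemma \ref{typeI} lets us replace $M$ by $M_0$. So assume that $M\leq M_0$, and put $a=u_{\leq M}$.

Let $\Theta'$ be the spatial mean of $F_z(a)$. The term $\Theta'u_K$ then cancels the zero mode of $F_z(a)$. We have $\|\nabla DF(a)\|_\infty\la M_0^3$. Hence applying $P_{\leq M_0^4}$ to $F_z(a)$ and $F_{\bar z}(a)$ costs $\la|I|/M_0$. There remain $O(M_0^{12})$ Fourier modes $V(s)e^{ik\cdot x}$. Their coefficients satisfy $|V|\la1$ and $|V'|\la\|\partial_sa\|_\infty\la M_0^{5/2}$.

Write $u(s)=\sum_\xi c_\xi(s)e^{i\xi\cdot x-i|\xi|^2s}$. On the region $|\xi|\sim K$ we have
\[\|c\|_{\ell^2}\la K^{-1},\qquad\|\partial_sc\|_{\ell^2}\la K^{-1}\|u\|_\infty^4.\]
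At a fixed point $x$, a mode $k\neq0$ of $F_z(a)$ contributes
\[K^{-1/2}\sum_{|\xi|\sim K}m(\xi)\int_Ie^{i\Theta}V\,c_{\xi-k}\,e^{is\Omega}\,ds,\qquad\Omega=|\xi|^2-|\xi-k|^2,\]
with $|m|\lesssim1$. There are $O(K^{5/2})$ frequencies $\xi$ with $|\Omega|\leq K^{1/2}$. By Cauchy--Schwarz they contribute $\la K^{-1/4}|I|$. For the others we integrate by parts in $s$ and use \eqref{qk}, obtaining $\la K^{-1/2}(1+M_0^{5/2}|I|+Z)$.

The modes of $F_{\bar z}(a)$ have the phase $|\xi|^2+|\xi-k|^2\sim K^2$, so the second argument applies to all their terms. Summing over the modes gives $\la K^{-1/100}(1+|I|+Z)$.
\end{proof}

\begin{prop}\label{far}
Let $I$ be an interval with left endpoint $t_0$, let $K\geq2$, and let $\mu_K$ be the supremum of $\kappa_K(s)$ over $c_0/K\leq s\leq|I|$ (zero if there is no such $s$). Then for $t\in I$,
\[\ell_K(t)\leq b_K(t;t_0)+B^C(1+|I|)\big[K^{-c}(1+Z)+\mu_K^c(1+\wt Z_K+\sigma_K)\big].\]
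\end{prop}
\begin{proof}
Use \eqref{dec} with $N=K$ and $M=K^{1/100}$. Then
\begin{equation}\label{gauge}(i\partial_t+\Delta)(e^{i\Theta}u_K)=e^{i\Theta}(\mathcal L+\mathcal D_KG_1+P_KG_2+R_K).\end{equation}
Given $t_0\leq t_1\leq t-c_0/K$, integrate this over $[t_0,t_1]$ and propagate freely to time $t$. The gauge does not change $L^\infty$ norms. Lemmas \ref{low} and \ref{typeI} bound the first three terms. The last one contributes
\[\lesssim K^2\int_{t_0}^{t_1}\kappa_K(t-s)K^{1/2}\|R_K\|_1\,ds\la\mu_K^{1/2}(1+|I|)^{1/3}\big(\sigma_K+K^{-c}Z\big)^{2/3},\]
by H\"older's inequality, \eqref{k2} with $r=3/2$, and \eqref{rk}.
\end{proof}

\begin{prop}\label{count}
If $|I|\leq1$, then $Z(I)\leq A$.
\end{prop}
\begin{proof}
Let $N_1=A_0^{C}$ with $C$ large. First suppose that $|I|\leq N_1^{-2}$ and $z(I)\leq A_0^4$. Then $Z\la A_0^4$ by \eqref{zn}. By Proposition \ref{far} and \eqref{k3},
\[\ell_K(t)\leq b_K(t;t_0)+\frac1{2\Lambda}\qquad(K\geq N_1/A_0).\]
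By Corollary \ref{chain}, every bubble of frequency at least $N_1$ is thus attached to one of the pairs $(K,J)$ in \eqref{lincount}. The bubbles attached to one pair have frequency at most $A_0K$, and lie in a time interval of length $\lesssim\Lambda^4K^{-2}$. Each frequency below $N_1$ has at most two cells meeting $I$. So the number $n$ in \eqref{zn} satisfies $n\la\Lambda^7A_0^2+\log N_1$, and hence $z\la Z\la A_0^3$.

This improves the assumption on $z$. Since $z$ depends continuously on the right endpoint of $I$, we get $Z\la A_0^3$ on every interval of length at most $N_1^{-2}$. Subadditivity finishes the proof.
\end{proof}

We next localize \eqref{zn} in frequency.

\begin{prop}\label{lts}
Let $|I|\leq1$ and $N\leq\infty$. If $ML\leq N$, then
\begin{equation}\label{lts1}\sum_{ML\leq K\leq N}Z_K\la1+\sum_{M/L\leq K\leq N}z_K+\sigma_N.\end{equation}
If $ML_1\leq N$ and there is no bubble during $I$ with frequency in $[M,N]$, then
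\begin{equation}\label{lts2}\sum_{ML_1\leq K\leq N}Z_K\la1+\sigma_N.\end{equation}
\end{prop}
\begin{proof}
By subdividing $I$, it suffices for \eqref{lts1} to show that the left side is $\la1$ when $\sum_{M/L\leq K\leq N}z_K+\sigma_N\leq1$. We use \eqref{gauge} with the present $M$ and $N$. We estimate each part of the Duhamel formula in $\|\cdot\|_{3,K}$ by Proposition \ref{stri}, and then take the $\ell^3$ norm over $ML\leq K\leq N$.

The free part is $\la1$. By \eqref{dec2}, \eqref{qk} and Proposition \ref{count}, the terms $G_1$ and $G_2$ contribute
\[\la\int\|W\|_\infty\,dt\la\sum_{M<K'\leq N}\wt z_{K'}\la1+AL^{-1/42}\la1.\]
By \eqref{rk}, the term $R_K$ contributes $\la1+(AL^{-1/4})^{2/3}\la1$.

Let $w_K$ be the Duhamel integral of $e^{i\Theta}\mathcal L$. By \eqref{qk}, $K\int\|\mathcal L\|_2\,dt\la A$, so $\|w_K\|_{14/5,K}\la A$. By Lemma \ref{low}, $K^{-1/2}\|w_K\|_{L^\infty_{t,x}}\la A(M/K)^c$. Interpolation gives $\|w_K\|_{3,K}\la A(M/K)^{c/15}$, which sums to $\la1$. This proves \eqref{lts1}.

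For \eqref{lts2}, let $S_j$ be the sum of $Z_K$ over $ML^{2j}\leq K\leq N$. In the absence of bubbles $z_K\leq\eta^{1/2}Z_K$. So \eqref{lts1} gives $S_{j+1}\leq B^C(1+\sigma_N)+S_j/2$. Since $S_0\leq A$ and $L^{2\log_2A}\leq L_1$, the claim follows after $\log_2A$ steps.
\end{proof}

\subsection{Increment of energy: a barrier in frequency}\label{incr}
Let $\tau=\Lambda^{-C}$, with $C$ large. Call a pair $(N,I)$ \emph{quiet} if $|I|\leq\tau$, $N\geq L_1^3$, and there is no bubble during $I$ with frequency in $[N/L_1^3,N]$. The point of the next result is that its bounds are polynomial in $B$.

\begin{prop}\label{quiet}
If $(N,I)$ is quiet, then $\sigma_N(I)\leq\Lambda^7$. If moreover there is a bubble of frequency $2N$ during $I$, then at the left endpoint $t_0$ of $I$ we have $e_K(t_0)\gtrsim1/\Lambda$ for some $K\in[N/\Lambda,\Lambda^8N]$.
\end{prop}
\begin{proof}
The bound on $\sigma_N$ holds for all sufficiently large $N$, because $u$ is smooth. We argue by downward induction. Assume the bound for all quiet pairs with frequency $N'=\Lambda^7N$. Let $n(I)$ be the number of $N$-cells which contain a time $t\in I$ at which there is a bubble with frequency in $(N,N']$.

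(1) \emph{We show that $\sigma_N(I)\la1+n(I)$.} Each of these cells contributes $\la1$. The rest of $I$ consists of at most $n(I)+1$ intervals. Let $I'$ be a compact subinterval of one of them. Then $(K,I')$ is quiet for every $K\in[N,N']$. On $I'$ we have $\sigma_{N'}\leq\Lambda^7$ by induction, and $z_K\leq\eta^{1/2}Z_K\leq\frac12(1+\sigma_K)$ by \eqref{lts2}. So \eqref{sig1} gives
\[\sigma_K\leq(K/N')^2\Lambda^7+\frac12\sum_{K<K'\leq N'}(K/K')^2(1+\sigma_{K'}).\]
By downward induction on $K$, $\sigma_K\leq1+2(K/N')\Lambda^7$. In particular $\sigma_N(I')\leq3$, which proves the claim.

(2) \emph{Suppose that $n(I)\leq\Lambda^6$.} Then $\sigma_N\leq\Lambda^7$ by (1). Put $N''=\Lambda^8N$. By \eqref{lts2}, the sum of $Z_K$ over $N/L_1^2\leq K\leq N$ is $\la\Lambda^7$. By \eqref{sig2}, $z_K$ and $\sigma_K$ are at most $\Lambda^{23}$ for $N<K\leq N''$. Now \eqref{lts1}, with $M=N/L_1$ and upper frequency $N''$, shows that the sum of $Z_K$ over $N/L_1^2\leq K\leq N''$ is $\la\Lambda^{24}$. Using Proposition \ref{count} for the lower frequencies, and \eqref{sig1}, we obtain
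\[\wt Z_K+\sigma_K\la\Lambda^{24}\qquad(N/\Lambda\leq K\leq N'').\]
For these $K$, Proposition \ref{far} and \eqref{k3} give
\[\ell_K(t)-b_K(t;t_0)\la K^{-c}A+(\tau+K^{-1})^c\Lambda^{24}.\]
By the choice of $\tau$, the left side is at most $1/(2\Lambda)$.

Start from any bubble in $I$ with frequency in $(N,N']$, and apply Proposition \ref{anc} repeatedly. Since $(N,I)$ is quiet, alternative (a) never leads out of $(N,N']$. So we end with (b), within a time $2\Lambda^2N^{-2}$ of the original bubble. At that point
\begin{equation}\label{root}b_K(s;t_0)\geq\frac1{2\Lambda},\qquad N/\Lambda\leq K\leq N''.\end{equation}
By \eqref{lincount} this happens on $\la\Lambda^3$ cells, each of length at most $\Lambda^2N^{-2}$. Therefore $n(I)\la\Lambda^5$.

(3) If $n(I)>\Lambda^6$, we can shorten $I$ from the right so that $n(I)=\Lambda^6$, and this contradicts (2). So the hypothesis of (2) always holds. This closes the induction. The last assertion follows from \eqref{root}, since $b_K(s;t_0)\lesssim e_K(t_0)$.
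\end{proof}

\begin{lem}\label{flux}
On any interval, $\displaystyle\int\Big|\frac d{dt}E[u_{\leq N}]\Big|\,dt\la\sum_K\theta(K,N)^{1/42}Z_K$.
\end{lem}
\begin{proof}
Let $P=P_{\leq N}$, $y=Pu$, $h=u-y$ and $R=PF(u)-F(y)$. Then
\[\Big|\frac d{dt}E[y]\Big|\leq|\langle\nabla R,\nabla y\rangle|+|\langle R,F(y)\rangle|.\]
Put $\Sigma=\sum_{K\leq N}(K/N)q_K$. Selecting the largest frequency, and using $U_K^2\la K$, we have
\[N^{-1}\big(\|y\|_\infty^3\|\nabla y\|_\infty+\|y\|_\infty^6\big)\la\Sigma.\]
Write $\nabla R=[P,DF(y)]\nabla u+P\big((DF(u)-DF(y))\nabla u\big)$. The commutator has norm $\lesssim N^{-1}\|\nabla DF(y)\|_\infty\la\Sigma$ on $L^2$. Hence
\[|\langle\nabla R,\nabla y\rangle|\la\Sigma+\|\nabla y\|_\infty\big(\|h\|_2\|y\|_\infty^3+\|h\|_8^4\big)\la\Sigma+N^{3/2}\|h\|_8^4.\]
Next write $R=P(F(u)-F(y))-(1-P)F(y)$. Since $\|F(y)\|_2\la\|y\|_\infty^2$,
\[|\langle R,F(y)\rangle|\la N^{-1}\|y\|_\infty^6+\|h\|_5^5\|y\|_\infty^5\la\Sigma+N^{5/2}\|h\|_5^5.\]
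By \eqref{lp}, both terms involving $h$ are $\la\sum_{K>N}(N/K)^{1/2}K^2b_K^3$. Integrate in time and use \eqref{qk}.
\end{proof}

\begin{prop}\label{growth}
There is an absolute constant $C_*$, with $A\leq\exp(B^{C_*})$, such that
\[1+\|u(t)\|_{H^2}\leq\exp(B^{C_*})\big(1+\|u(t_0)\|_{H^2}\big)\qquad(|t-t_0|\leq1).\]
\end{prop}
\begin{proof}
Since $1/\tau$ is at most a fixed power of $B$, it suffices to treat $I=[t_0,t_1]$ with $|I|\leq\tau$. Let $H_0=1+\|u(t_0)\|_{H^2}$ and $D=\Lambda^{37}$, and let $N_0\geq2^D$ be dyadic with $N_0\sim2^DH_0$. \emph{Block $j$} consists of the $D$ dyadic frequencies in $[2^{jD}N_0,2^{(j+1)D}N_0)$. Let $\mathcal E_j(t)$ be the average of $E[u_{\leq N}(t)]$ over $N$ in block $j$, and let $\mathcal E_\infty=E[u]$.

(1) \emph{Two properties of $\mathcal E_j$.} Let $N<N'\leq\infty$. Since $\Phi(|z|^2)$ is convex in $z$, the potential energy of $u_{\leq N'}$ is at least that of $u_{\leq N}$ minus
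\[\|F(u_{\leq N})\|_2\|u_{\leq N'}-u_{\leq N}\|_2\la N^{-1}\|u_{\leq N}\|_\infty^2.\]
The sum of the right side over all $N$ is $\la1$. The kinetic energy of $u_{\leq N'}$ exceeds that of $u_{\leq N}$ by $\gtrsim e_K^2$, for any $K\in(N,N']$. Averaging, we get for $j<j'\leq\infty$ and any $K$ in a block strictly between them,
\begin{equation}\label{comp}\mathcal E_{j'}(t)-\mathcal E_j(t)\geq B^{-1}e_K(t)^2-B^C/D.\end{equation}

Next, suppose that there is no bubble in blocks $j+1,\dots,j+5$ during an interval $I'\subset I$. The top frequency of block $j+5$ forms a quiet pair with $I'$. By Proposition \ref{quiet} and \eqref{lts2}, the sum of $Z_K(I')$ over blocks $j+2,\dots,j+5$ is $\la\Lambda^7$. Average Lemma \ref{flux} over block $j+3$, and use Proposition \ref{count} for the remaining frequencies. This gives
\begin{equation}\label{osc}|\mathcal E_{j+3}(t)-\mathcal E_{j+3}(t')|\la\Lambda^7/D=\Lambda^{-30}\qquad(t,t'\in I').\end{equation}

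(2) \emph{Choice of the barrier.} The numbers $m_j=\min_{t\in I}\mathcal E_j(t)$ lie in $[0,B^C]$. So there is $j\in\{0,7,\dots,7(D-1)\}$ with $m_{j+7}\leq m_j+B^C/D$. Let $t_*\in I$ minimize $\mathcal E_{j+7}$. Then $\mathcal E_{j+7}(t_*)\leq\mathcal E_j(t_*)+B^C/D$, and \eqref{comp} gives
\begin{equation}\label{gap}e_K(t_*)^2\la1/D\quad\text{for $K$ in blocks }j+1,\dots,j+6.\end{equation}

We claim that there is no bubble in blocks $j+1,\dots,j+5$ during $I$. There is none at $t_*$, by \eqref{gap}. By time reversal it suffices to rule out a first time $t'>t_*$ at which one occurs. At such a time, \eqref{osc} and \eqref{comp} give
\[\mathcal E_{j+3}(t')\leq\mathcal E_{j+7}(t_*)+B^C\Lambda^{-30}\leq m_j+2B^C\Lambda^{-30}\leq\mathcal E_j(t')+2B^C\Lambda^{-30}.\]
By \eqref{comp}, $e_K(t')^2\la\Lambda^{-30}$ in blocks $j+1$ and $j+2$, so these blocks contain no bubble at time $t'$.

Let $2N$ be the lowest frequency of a bubble at time $t'$ in blocks $j+3,\dots,j+5$. The pair $(N,[t_*,t'])$ is quiet. Proposition \ref{quiet} therefore gives $e_K(t_*)\gtrsim1/\Lambda$ for some $K$ in blocks $j+2,\dots,j+6$. This contradicts \eqref{gap} and proves the claim.

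(3) \emph{Conclusion.} We have $|\mathcal E_\infty-\mathcal E_{j+3}(t_0)|\la H_0/N_0\lesssim2^{-D}$. By the claim, \eqref{osc} holds on all of $I$, so $\mathcal E_\infty-\mathcal E_{j+3}(t)\la\Lambda^{-30}$ for $t\in I$. By \eqref{comp}, there is no bubble in any block above $j+3$. Hence there is no bubble during $I$ with frequency at least $M_1=2^{7D^2}N_0$.

Now \eqref{lts2} with $N=\infty$ gives $\sum_{K\geq M_1L_1}Z_K\la1$. With $M=M_1L_1^2$, Proposition \ref{count} then yields $\sum_{K>M}\wt z_K\la1$. Proposition \ref{h2} gives $\|u(t)\|_{H^2}\leq\exp(\Lambda^{75})H_0$ on $I$.
\end{proof}

\subsection{Completion of the proofs}\label{fin}
The nonlinearity in \eqref{nls0} is smooth and $H^2$ is an algebra. So \eqref{nls0} is locally well-posed in $H^2$, with a lifespan bounded below in terms of $\|u_0\|_{H^2}$, and smoothness persists. By continuous dependence and time reversal, it suffices to prove the stated bounds a priori, for smooth data and $t\geq0$.

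Suppose that $\|u\|_{H^2}\leq H$ on a compact interval, with $H\geq1$. Then $|u|^2\leq\rho_0$ for some $\rho_0\sim H^2$. Take
\[f(\rho)=\rho^2\log^\gamma\big(e+\rho_0\chi_0(\rho/\rho_0)\big),\]
where $\chi_0$ is smooth and nondecreasing, equals $x$ for $x\leq1$, and is constant for $x\geq2$. Then $u$ solves \eqref{nls}. By conservation of energy, \eqref{hyp} holds with
\begin{equation}\label{B}B=B_0\log^\gamma(e+H),\end{equation}
where $B_0$ depends only on $\lambda$ and on an upper bound for $E[u_0]$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $[0,T]$ lie in the interval of existence, and let $H=1+\sup_{[0,T]}\|u\|_{H^2}$. Iterating Proposition \ref{growth} and using \eqref{B}, we get
\[\log H\leq\log(1+\|u_0\|_{H^2})+(1+T)B_0^{C_*}\log^{C_*\gamma}(e+H).\]
Since $C_*\gamma\leq1/2$, this implies $\log H\leq C_0(1+T)^{1/(1-C_*\gamma)}$. In particular the solution is global.
\end{proof}

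\begin{proof}[Proof of Theorem \ref{main2}]
Let $\nu$ be as in \eqref{k4}, and let $\nu_1>0$ be sufficiently small in terms of $\nu$. We claim that for all $H$ that are large in terms of $\lambda$ and $E[u_0]$,
\begin{equation}\label{step}\|u(t_0)\|_{H^2}\leq H\quad\Longrightarrow\quad\|u(t)\|_{H^2}\leq H^2\quad\text{for }0\leq t-t_0\leq H^{\nu_1}.\end{equation}
By continuity we may assume the bound $H^2$ on an interval $I=[t_0,t_1]$ with $|I|\leq H^{\nu_1}$, provided we improve it. By \eqref{B}, $A=H^{o(1)}$ as $H\to\infty$. So $Z(I)\leq H^{2\nu_1}$ by Proposition \ref{count}.

For $K\geq H$, Proposition \ref{far} and \eqref{k4} give
\[\ell_K(t)\lesssim H/K+H^{4\nu_1}K^{-c\nu}\lesssim(H/K)^{\nu_2},\qquad\nu_2=c\nu/2\leq1/3.\]
In particular $\ell_K<1/\Lambda$ for $K\geq H^{5/4}$. By Corollary \ref{chain}, there is no bubble of frequency at least $H^{4/3}$. Lemma \ref{env} therefore applies with $\omega_K=(H^{4/3}/K)^{\nu_2}$, and gives $z_K\la(H^{4/3}/K)^{\nu_2/2}Z_K$. Take $M=H^{3/2}$. Separating the frequencies below and above $H^{17/12}$, we obtain
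\[\sum_{K>M}\wt z_K\la Z\big(H^{-1/504}+H^{-\nu_2/24}\big)\leq H^{-\nu_1}.\]
Proposition \ref{h2} now gives $\|u(t)\|_{H^2}\la H^{3/2+2\nu_1}$, which is less than $H^2/2$. This proves \eqref{step}.

Choose $H_0\geq\|u_0\|_{H^2}$ large. Put $H_{j+1}=H_j^2$, $T_0=0$ and $T_{j+1}=T_j+H_j^{\nu_1}$. By \eqref{step}, $\|u(t)\|_{H^2}\leq H_{j+1}$ on $[T_j,T_{j+1}]$. For $j\geq1$ and $t$ in this interval, $H_{j+1}=H_{j-1}^4\leq t^{4/\nu_1}$. The theorem follows with $C(d)=4/\nu_1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B1} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, \emph{Geom. Funct. Anal.} 3 (1993), 107--156.
\bibitem{B2} J. Bourgain, On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE, \emph{Int. Math. Res. Not.} (1996), 277--304.
\bibitem{B3} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, \emph{J. Amer. Math. Soc.} 12 (1999), 145--171.
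\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, Non-radial implosion for the defocusing nonlinear Schr\"odinger equation in $\mathbb T^d$ and $\mathbb R^d$, arXiv:2410.04532.
\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\mathbb R^3$, \emph{Comm. Pure Appl. Math.} 57 (2004), 987--1014.
\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\mathbb R^3$, \emph{Ann. of Math.} 167 (2008), 767--865.
\bibitem{De} Y. Deng, Growth of higher Sobolev norms for energy critical NLS on irrational tori: small energy case, arXiv:1702.05617.
\bibitem{DG} Y. Deng and P. Germain, Growth of solutions to NLS on irrational tori, arXiv:1702.04978.
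\bibitem{DGG} Y. Deng, P. Germain and L. Guth, Strichartz estimates for the Schr\"odinger equation on irrational tori, \emph{J. Funct. Anal.} 273 (2017), 2846--2869.
\bibitem{Do} B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$, \emph{J. Amer. Math. Soc.} 25 (2012), 429--463.
\bibitem{HTT} S. Herr, D. Tataru and N. Tzvetkov, Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\mathbb T^3)$, \emph{Duke Math. J.} 159 (2011), 329--349.
\bibitem{IP} A. Ionescu and B. Pausader, The energy-critical defocusing NLS on $\mathbb T^3$, \emph{Duke Math. J.} 161 (2012), 1581--1612.
\bibitem{KV1} R. Killip and M. Vi\c san, The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher, \emph{Amer. J. Math.} 132 (2010), 361--424.
\bibitem{KV2} R. Killip and M. Vi\c san, Global well-posedness and scattering for the defocusing quintic NLS in three dimensions, \emph{Anal. PDE} 5 (2012), 855--885.
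\bibitem{KV3} R. Killip and M. Vi\c san, Scale invariant Strichartz estimates on tori and applications, \emph{Math. Res. Lett.} 23 (2016), 445--472.
\bibitem{Kw} B. Kwak, Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\mathbb T^d$, preprint (2024).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022), 247--413.
\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, \emph{Anal. PDE} 10 (2017), 1123--1147.
\bibitem{R} T. Roy, Scattering above energy norm of solutions of a loglog energy-supercritical Schr\"odinger equation with radial data, \emph{J. Differential Equations} 250 (2011), 292--319.
\bibitem{Str} N. Strunk, Strichartz estimates for Schr\"odinger equations on irrational tori in two and three dimensions, \emph{J. Evol. Equ.} 14 (2014), 829--839.
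\bibitem{T1} T. Tao, Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schr\"odinger equation for radial data, \emph{New York J. Math.} 11 (2005), 57--80.
\bibitem{T2} T. Tao, Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data, \emph{J. Hyperbolic Differ. Equ.} 4 (2007), 259--265.
\bibitem{T3} T. Tao, Quantitative bounds for critically bounded solutions to the Navier--Stokes equations, \emph{Proc. Sympos. Pure Math.} 104 (2021), 149--193.
\bibitem{Z} X. Zhu, Polynomial upper bounds on Sobolev norms for the 4D energy-critical NLS on irrational tori: the small-energy case, arXiv:2612.00977.
\end{thebibliography}

\end{document}
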